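\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\d{{\rm d}}
\def\l{\langle}
\def\r{\rangle}
\def\one{\mathbf 1}
\def\tr{\operatorname{tr}}
\def\op{{\rm op}}
\def\m{\mathsf m}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[The three-dimensional simplex Hilbert transform]{Near-boundedness of the three-dimensional simplex Hilbert transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the three-dimensional simplex Hilbert transform, truncated to $N$ dyadic scales, has norm $O_\eps(N^\eps)$ on $L^4\times L^4\times L^4\times L^4$ for every $\eps>0$. Earlier estimates lose a fixed power of $N$. The bound is uniform over Mikhlin multipliers. It passes to three commuting flows and to the trilinear Hilbert transforms, uniformly in their slopes, and it lowers the known exponent in every higher dimension. The proof combines a multiscale regularity lemma, a sparse stopping time, and a triangular estimate which is linear in a local operator norm.
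\end{abstract}
\maketitle

\section{Introduction and main results}

Multilinear singular integrals with linear modulation symmetries have a well developed theory. The bilinear Hilbert transforms were bounded by Lacey and Thiele \cite{LT}, and the corresponding class of multipliers by Muscalu, Tao and Thiele \cite{MTT}. Culiuc, Di Plinio and Ou \cite{CDO} strengthened these bounds to a domination by positive sparse forms. With one more input function, invariance under quadratic modulations appears, and the wave packet analysis behind these results no longer suffices.

This article concerns that next case, in its most general formulation. For $x=(x_0,\dots,x_d)\in\R^{d+1}$, let $x^j\in\R^d$ be obtained by deleting $x_j$. The \emph{simplex form} of dimension $d$ with kernel $K$ is
\[
\Lambda_K(F_0,\dots,F_d)=\int_{\R^{d+1}}\prod_{j=0}^dF_j(x^j)\,K(x_0+\dots+x_d)\,\d x .
\]
The choice $K(t)=\mathrm{p.v.}\,1/t$ gives the simplex Hilbert transform, which is conjectured to obey H\"older type bounds; see \cite{KTZ,ZK,DKT}. Such a bound controls all $d$-linear Hilbert transforms at once, uniformly in their slopes.

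Progress is measured by the growth of the norm with the number of scales. For $N\ge2$, let $\mathcal K_N$ consist of the following kernels:
\begin{itemize}
\item the truncations $t^{-1}\one_{\{a<|t|<b\}}$ with $b/a\le 2^N$;
\item the kernels whose Fourier transform $m$ is supported in some annulus $\{a\le|\xi|\le2^Na\}$ and satisfies
\begin{equation}\label{mik}
\sup_\xi|\xi|^l|m^{(l)}(\xi)|\le C_l,\qquad l\ge0,
\end{equation}
for a fixed sequence $(C_l)$.
\end{itemize}
H\"older's inequality gives the bound $O(N)$. For truncations of $1/t$, Tao \cite{Tao} obtained $o(N)$ for the multilinear Hilbert transforms, and Zorin-Kranich \cite{ZK} did so for the simplex forms. Durcik, Kova\v c and Thiele then saved a power.

\begin{theorem}[\cite{DKT}]\label{ThmDKT}
For the truncations of $1/t$ in $\mathcal K_N$, the form $\Lambda_K$ has norm $O(N^{1-2^{1-d}})$ on $L^{2^d}\times L^{2^d}\times L^{2^{d-1}}\times\dots\times L^2$.
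\end{theorem}

The case $d=2$, the triangular Hilbert transform, was recently bounded at the symmetric point in preprints of OpenAI \cite{O1,O2}. The trilinear Hilbert transform with slopes $1,2,3$ was bounded in \cite{O3}, and Hu \cite{Hu} gave a sparse bound for it. A curved variant of the case $d=3$ is studied in \cite{DFR}. For the flat form with $d=3$, Theorem \ref{ThmDKT} gives $N^{3/4}$, and the triangular theorem combined with the Cauchy--Schwarz argument of Section \ref{SecCor} gives $N^{1/2}$. We know of no better estimate. Our main result replaces these exponents by an arbitrarily small one.

\begin{theorem}\label{ThmMain}
Let $d=3$ and $\eps>0$. There is a constant $C$, depending only on $\eps$ and $(C_l)$, such that for all $N\ge2$
\[
\sup_{K\in\mathcal K_N}|\Lambda_K(F_0,F_1,F_2,F_3)|\le CN^\eps\prod_{j=0}^3\|F_j\|_{L^4(\R^3)} .
\]
\end{theorem}

\begin{remark}[What remains open]
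We do not prove the conjectured bound with no dependence on $N$. The proof balances a loss $\lambda^{-1}$ against a gain $\lambda$ at each level $\lambda$ of a decomposition, and leaves no decay with which to sum the levels.
\end{remark}

\begin{corollary}\label{CorFlow}
Let $\tau_1^t,\tau_2^t,\tau_3^t$ be commuting, jointly measurable, measure preserving flows on a $\sigma$-finite measure space. For $K\in\mathcal K_N$ and the constant $C$ of Theorem \ref{ThmMain},
\[
\Big\|\int_\R\prod_{j=1}^3(f_j\circ\tau_j^{-t})\,K(t)\,\d t\Big\|_{4/3}\le CN^\eps\prod_{j=1}^3\|f_j\|_4 .
\]
In particular, this holds for $\int f_1(x-\beta_1t)f_2(x-\beta_2t)f_3(x-\beta_3t)K(t)\,\d t$, uniformly in $\beta\in\R^3$.
\end{corollary}

\begin{corollary}\label{CorHigh}
Let $d\ge4$ and $\eps>0$. For $K\in\mathcal K_N$, the form $\Lambda_K$ has norm $O(N^{1-2^{3-d}+\eps})$ on $L^2\times L^4\times\dots\times L^{2^{d-3}}\times(L^{2^{d-1}})^4$.
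\end{corollary}

\subsection*{Structure of the article and proof techniques}
As in \cite{CDO}, we first dominate all kernels by a positive model form, and later pass to shifted dyadic grids. The reduction to the model, Theorem \ref{ThmModel}, is in Section \ref{SecModel}.

The idea of the proof is as follows. If $F_0$ is an \emph{atom}, that is, a product of three functions of two variables, then it can be absorbed into $F_1,F_2,F_3$. Freezing $x_0$ leaves a triangular form. In Section \ref{SecAtoms} we split a function into atoms of total mass $\lambda^{-1}$ and a part whose correlation with every atom is at most $\lambda$. This is a multiscale version of weak regularity \cite{FK,Gow}, organized by a bisection in the spirit of \cite{CK}. The concentration of atoms at small scales is handled by a sparse stopping time of the kind used in \cite{CDO}.

In Section \ref{SecTri} we show that the triangular form gains a full power of $\lambda$ on the uniform parts, even when these vary with the scale. The matrix energy used there, its dissipation under the heat flow, and its combination with a trace inequality follow the method of \cite{O1,O2} as we understand it. Gaussian telescoping for entangled forms goes back to \cite{Kov,Dur}. We need a different statement from those of \cite{O1,O2}, and prove it in full.

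Section \ref{SecProof} proves Theorem \ref{ThmModel}. The pieces of the decomposition have no useful pointwise bounds, so we control their averages along line segments by a second stopping time. The corollaries are proved in Section \ref{SecCor}.

\subsection*{Notation}
In Sections \ref{SecModel}--\ref{SecProof} we fix $0<\eps\le\frac1{10}$, take $N=2^n$ large depending on $\eps$, and set $L=N^\eps$. The inputs $F_j$ are taken real, which loses no generality. Constants in $\lesssim$ may depend on $\eps$ and $(C_l)$. The symbol $\lessapprox$ allows in addition a power of $n$ depending on $\eps$.

We write $h_s=s^{-1}h(\cdot/s)$ for dilations, $\l f\r_Q$ for averages, and $\l f\r_{Q,2}=\l f^2\r_Q^{1/2}$. For a square $R=I\times I'$, let
\[
\|M\|_{\op,R}=\sup\big\{|\l M\cdot\phi\otimes\psi\r_R|:\ \l\phi\r_{I,2}\le1,\ \l\psi\r_{I',2}\le1\big\}.
\]
This is at most the largest of the corresponding norms on the dyadic subsquares of any fixed size.

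A \emph{block} is a set $\{a2^l+1,\dots,(a+1)2^l\}\subset\{1,\dots,N\}$. A \emph{block sequence} is a sequence of functions $V(k)$, $1\le k\le N$, together with a length $2^l$, such that $V(k)=V_\sigma$ is constant on each block $\sigma$ of that length. Its \emph{density} is $\sum_\sigma V_\sigma^2$, and its \emph{energy} is the integral of the density.

\section{Positive model forms}\label{SecModel}

\subsection{The model}
Let $\gamma$ be the standard Gaussian density and $\varphi(x)=x\gamma(x)\one_{[-L,L]}(x)$. For $1\le k\le N$ define
\[
T_k(V_0,\dots,V_3)=\int_{2^{-k}}^{2^{1-k}}\!\!\int_{|u_0+\dots+u_3|\le Ls}\Big|\int_{\R^4}\prod_{j=0}^3V_j(x^j)\varphi_s(x_j-u_j)\,\d x\Big|\frac{\d u}{Ls}\frac{\d s}s .
\]
Taking absolute values inside gives a simplex form whose kernel has $L^1$ norm $O(1)$. Hence
\begin{equation}\label{triv}
T_k(V_0,\dots,V_3)\lesssim\prod_j\|V_j\|_{p_j},\qquad 1\le p_j\le\infty,\quad\sum_j\tfrac1{p_j}=1.
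\end{equation}

\begin{theorem}\label{ThmModel}
If $E_j\subset\R^3$ are bounded sets and $|F_j|\le\one_{E_j}$, then
\begin{equation}\label{model}
\sum_{k=1}^NT_k(F_0,\dots,F_3)\lesssim N^{9\eps}\prod_j|E_j|^{1/4}.
\end{equation}
\end{theorem}

\subsection{Reduction of Theorem \ref{ThmMain} to Theorem \ref{ThmModel}}
A truncation of $1/t$ differs by $O(1)$ in $L^1$ from the kernel of a smooth truncation of $-i\pi\operatorname{sign}\xi$. So we need only treat multipliers satisfying \eqref{mik}. After dilating and enlarging $N$, assume that $m$ is supported in $2\le|\xi|\le2^{N-1}$.

Take a smooth even $\zeta$, supported in $\frac12\le|\xi|\le2$, with $\int_0^\infty\zeta(s)\,\d s/s=1$. Then $m(\xi)=\int_{2^{-N}}^1m(\xi)\zeta(s\xi)\,\d s/s$. Write
\[
m(\xi/s)\zeta(\xi)=\widehat{\eta^s}(\xi)\,\xi^4e^{-2\xi^2},
\]
where the $\eta^s$ form a bounded set of Schwartz functions. The factor $\xi^4e^{-2\xi^2}$ is the Fourier transform of the fourfold convolution of $x\gamma(x)$. Truncating $\eta^s$ and $x\gamma(x)$ to $[-L,L]$ changes each single scale kernel by $O(1/N)$ in $L^1$. Therefore
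\[
|\Lambda_K(F)|\lesssim L\sum_kT_k(F)+\prod_j\|F_j\|_4 .
\]

We may assume that the $F_j$ are bounded and compactly supported. By decreasing rearrangement, $F_j=\sum_{a\in\mathbb Z}F_{j,a}$, where $F_{j,a}$ lives on a set of measure at most $2^a$, $|F_{j,a}|\le2^{-a/4}b_{j,a}$, and $\|b_j\|_{\ell^4}\lesssim\|F_j\|_4$. By \eqref{model} and \eqref{triv},
\[
\sum_kT_k(F)\lesssim\sum_{a_0,\dots,a_3}\min\big\{N^{9\eps},\,N2^{-(\max a_j-\min a_j)/4}\big\}\prod_jb_{j,a_j}.
\]
Fix the differences $a_j-a_0$, use H\"older's inequality, and sum over the differences. This gives $n^3N^{9\eps}\prod\|F_j\|_4$. Since $\eps$ is arbitrary, Theorem \ref{ThmMain} follows.

\section{Atoms and uniform functions}\label{SecAtoms}

Fix a dyadic grid $\mathcal D^i$ for each variable $x_i$. Let $\ell_k=2^{b-k}$, where $b$ is the integer with $50L\le2^b<100L$. A \emph{$k$-interval} is a grid interval of length $\ell_k$. Products of two or three of them are \emph{$k$-squares} and \emph{$k$-cubes}. In this section, functions depend on a fixed triple of the variables.

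A \emph{$B$-atom} on a cube $Q$ is a product $g=g_1g_2g_3$, with one factor for each pair of variables. Each $g_i$ is supported on the corresponding face of $Q$ and satisfies $\l g_i\r_{Q,2}\le1$ and $|g_i|\le B$. We will use the Loomis--Whitney inequality for such products:
\begin{equation}\label{LW}
\l|g_1g_2g_3|\r_Q\le\prod_i\l g_i\r_{Q,2}.
\end{equation}
A function $U$ is \emph{$(\lambda,B)$-uniform at scale $k$} if $|\l Ug\r_Q|\le\lambda$ for every $B$-atom $g$ on a $k$-cube $Q$.

\subsection{Decomposition at one scale}

\begin{lemma}\label{LemProj}
Let $f\in L^2(\R^3)$ have compact support, and let $\lambda,H>0$, $B\ge1$, $1\le k\le N$. Then $f=U+D$, with both terms compactly supported, and:
\begin{itemize}
\item[a.] $\|U\|_2^2+\|D\|_2^2\le\|f\|_2^2$;
\item[b.] $|U|\le H$, and $U$ is $(\lambda,B)$-uniform at every scale $k'\le k$;
\item[c.] $D=\sum c_\alpha g^\alpha+Z$, where the sum is finite, $c_\alpha>0$, the $g^\alpha$ are $B$-atoms on $k$-cubes $Q_\alpha$, and
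\[
\tfrac\lambda3\sum c_\alpha|Q_\alpha|+H\|Z\|_1\le\|f\|_2^2.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We work on each $k$-cube $Q$ separately, in $L^2(Q,\d x/|Q|)$. Let $\mathcal A$ be the convex hull of the functions $3g/\lambda$, with $g$ a $B$-atom, and of the functions $Z\in L^2$ with $\l|Z|\r_Q\le1/H$. Its polar $\mathcal A^\circ$ consists of those $U$ with $|U|\le H$ and $|\l Ug\r_Q|\le\lambda/3$ for all $B$-atoms.

Let $U$ be the point of $\mathcal A^\circ$ nearest to $f$, and put $D=f-U$. Then
\[
t:=\l DU\r_Q=\max_{V\in\mathcal A^\circ}\l DV\r_Q\ge0,\qquad\l f^2\r_Q=\l U^2\r_Q+\l D^2\r_Q+2t.
\]
If $t=0$ then $D=0$, because $\mathcal A^\circ$ contains an $L^\infty$ ball. Otherwise $D\in t\overline{\mathcal A}$ by the bipolar theorem. Moreover $\overline{\mathcal A}\subset2\mathcal A$, since $\mathcal A$ is a convex neighborhood of $0$. This proves a.\ and c., and b.\ for $k'=k$.

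Now let $g$ be a $B$-atom on a larger cube $P$. For a $k$-cube $Q\subset P$, put $\mu_i(Q)=\max\{1,\l g_i\r_{Q,2}\}$. Then $g/\prod\mu_i(Q)$ restricts to a $B$-atom on $Q$. By \eqref{LW}, the mean of $\prod\mu_i(Q)$ over $Q\subset P$ is at most $2^{3/2}<3$. This completes b.
\end{proof}

\subsection{A sparse stopping time}
A \emph{decaying $B$-atom}, born on the $k_0$-cube $Q$, is a sequence $g(k)=\prod_ig_i\chi_{i,k}$ with the following properties:
\begin{itemize}
\item $g_1g_2g_3$ is a $B$-atom on $Q$;
\item $\chi_{i,k}$ is an indicator function of the same variables as $g_i$, which vanishes for $k<k_0$ and is nonincreasing in $k\ge k_0$;
\item $\l g_i\chi_{i,k}\r_{R,2}\le1$ for every $k$ and every $k$-square $R$.
\end{itemize}

\begin{lemma}\label{LemSparse}
Let $g$ be a $B$-atom on a $k_0$-cube $Q$, with $B\ge2$. There are finitely many decaying $B$-atoms $g^\alpha$, born on cubes $Q_\alpha\subset Q$, and numbers $c_\alpha>0$, such that
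\[
g=\sum c_\alpha g^\alpha(k)\quad(k_0\le k\le N),\qquad\sum c_\alpha|Q_\alpha|\lesssim(\log B)^{3/2}|Q|.
\]
\end{lemma}

\begin{proof}
Put $\mu_i(P)=3\max\{1,\l g_i\r_{P,2}\}$. The children of a cube $P$ are the maximal $k$-cubes $P'\subset P$, $k\le N$, with $\l g_i\r_{P',2}>\mu_i(P)$ for some $i$. They cover at most a third of $P$. Hence the family $\mathcal S$ consisting of $Q$ and its descendants is $\frac23$-sparse.

To $P\in\mathcal S$ we attach the coefficient $\prod\mu_i(P)$ and the atom $\prod g_i/\mu_i(P)$, restricted to $P$. From the scale of $P$ on, let $\chi_{i,k}$ be the indicator of the face of $P$, minus all $k'$-squares $R$ in it with $k'\le k$ and $\l g_i\r_{R,2}>\mu_i(P)$. This defines a decaying atom. The product $\prod_i\chi_{i,k}$ is the indicator of $P$ minus its children of scales $k'\le k$. For each $k$ these sets partition $Q$, which gives the identity.

Let $G_i$ be the dyadic maximal function of $g_i^2$ on the face of $Q$. The weak type $(1,1)$ bound and $G_i\le B^2$ give $\l G_i\r_Q\lesssim\log B$. By sparseness and \eqref{LW},
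\[
\sum_{P\in\mathcal S}|P|\prod_i\mu_i(P)\lesssim\int_Q\prod_i(1+G_i)^{1/2}\lesssim(\log B)^{3/2}|Q|.\qedhere
\]
\end{proof}

\subsection{Decomposition at all scales}
A block sequence $U$ is \emph{$(\lambda,B,H)$-regular} if, for each $k$, $|U(k)|\le H$ and $U(k)$ is $(\lambda,B)$-uniform at scale $k$.

\begin{proposition}\label{PropReg}
Let $V$ be a block sequence of compactly supported functions with energy $e<\infty$, and let $\lambda,H>0$, $B\ge2$. Then
\[
V(k)=\sum_{l=0}^nU_l(k)+\sum_\alpha c_\alpha g^\alpha(k)+Z(k).
\]
Here the $U_l$ are $(\lambda,B,H)$-regular block sequences of compactly supported functions, each of energy at most $e$. The $g^\alpha$ are finitely many decaying $B$-atoms, $c_\alpha>0$, and
\[
\lambda\sum c_\alpha|Q_\alpha|\lesssim n(\log B)^{3/2}e,\qquad H\|Z(k)\|_1\lesssim ne .
\]
\end{proposition}

\begin{proof}
On the blocks $\sigma$ of $V$, set $f_\sigma=V_\sigma$. Suppose that $f_\sigma$ is defined and that $\sigma$ has first half $\sigma^-$ and second half $\sigma^+$. Apply Lemma \ref{LemProj} at the scale $\min\sigma^+$ to write $f_\sigma=U_\sigma+D_\sigma$, and set
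\[
f_{\sigma^-}=D_\sigma,\qquad f_{\sigma^+}=U_\sigma .
\]
When $\sigma=\{k\}$, split $f_\sigma=U_\sigma+D_\sigma$ at scale $k$ and stop. By a., the sum of $\|f_\sigma\|_2^2$ over the blocks of any one length is at most $e$. By construction,
\[
V(k)=\Big(U_{\{k\}}+\sum_{\sigma:\,k\in\sigma^-}U_\sigma\Big)+\Big(D_{\{k\}}+\sum_{\sigma:\,k\in\sigma^+}D_\sigma\Big).
\]
Group the terms of the first bracket by the length of $\sigma$. By b., this gives at most $n+1$ regular block sequences of energy at most $e$. In the second bracket, apply c.\ and Lemma \ref{LemSparse} to each $D_\sigma$, and set the resulting decaying atoms to zero for $k>\max\sigma$.
\end{proof}

\subsection{From uniformity to operator norms}

\begin{lemma}\label{LemOp}
Let $B\ge2$, and let $U$ be $(\lambda,B^5)$-uniform at scale $k$, with $|U|\le\lambda B$. Let $I\times R$ be a $k$-cube with coordinates $(x,y,z)$. Let $g(y,z)$ satisfy $|g|\le B$ and $\l g\r_{R,2}\le1$. Then, for all $x\in I$ outside a set of measure at most $B^{-6}|I|$, and for all intervals $J$,
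\[
\|U(x,y,z)g(y,z)\one_J(y+z)\|_{\op,R}\lesssim\lambda\log B .
\]
\end{lemma}

\begin{proof}
Put $M_x=U(x,\cdot)g$, so that $|M_x|\le\lambda B^2$. Let $X$ be the set of $x\in I$ with $\|M_x\|_{\op,R}>\lambda$. For $x\in X$, the top singular vectors of $M_x$ are bounded by $B^2$. So there are $\phi(x,y)$ and $\psi(x,z)$, bounded by $B^2$ and of $L^2$ average at most one for each $x$, with $\l M_x\phi\psi\r_R>\lambda$. They can be chosen measurably from a countable dense family.

Suppose $|X|>B^{-6}|I|$. Multiply both $\phi$ and $\psi$ by $(|I|/|X|)^{1/2}\one_X(x)$. Then $g\phi\psi$ is a $B^5$-atom whose average against $U$ exceeds $\lambda$, a contradiction.

Now let $x\notin X$. Rescale $R$ to a unit square. We may assume $|J|\le2$. The function $h=\one_J*B^2\one_{[0,B^{-2}]}$ satisfies $\|\widehat h\|_1\lesssim\log B$ and $\|h-\one_J\|_1\lesssim B^{-2}$. Multiplication of a kernel by $e^{i\xi(y+z)}$ preserves its operator norm, so $M_xh(y+z)$ has norm $O(\lambda\log B)$. The remainder has norm $O(\lambda)$ by Schur's test.
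\end{proof}

\section{A localized triangular estimate}\label{SecTri}

For $i=1,2,3$, let $M_i$ be a function of the two variables among $x_1,x_2,x_3$ other than $x_i$. For $y\in\R$ put
\[
t_k^y(M_1,M_2,M_3)=\int_{2^{-k}}^{2^{1-k}}\!\!\int_{|y+u_1+u_2+u_3|\le2Ls}\Big|\int_{\R^3}\prod_{i=1}^3M_i\,\varphi_s(x_i-u_i)\,\d x\Big|\frac{\d u}{Ls}\frac{\d s}s .
\]
This form satisfies the trilinear analogue of \eqref{triv}. For a sequence $M(k)$, let
\[
\|M\|_V^2=\max_k\|M(k)\|_2^2+\max_{k_1<k_2<\cdots}\sum_l\|M(k_{l+1})-M(k_l)\|_2^2 .
\]

\begin{proposition}\label{PropTri}
Let the $M_i(k)$ be bounded and compactly supported, with $\|M_i(k)\|_{\op,R}\le\mu$ for all $i,k$ and all $k$-squares $R$. Then, uniformly in $y$,
\[
\sum_{k=1}^Nt_k^y\big(M_1(k),M_2(k),M_3(k)\big)\lessapprox L^4\mu\sum_{i=1}^3\|M_i\|_V^2 .
\]
\end{proposition}

\subsection{Two facts about matrices}
Let $X$ be a positive semidefinite matrix with eigenvalues $x_a$, and let $Y$ be symmetric with range contained in that of $X$. The second derivative of $\tr X^{3/2}$ in the direction $Y$ is
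\begin{equation}\label{hess}
\mathcal Q_X(Y)=\frac32\sum_{a,b}\frac{Y_{ab}^2}{\sqrt{x_a}+\sqrt{x_b}}=\frac3{2\pi}\int_0^\infty\tr\big((X+t)^{-1}Y\big)^2\,t^{1/2}\,\d t .
\end{equation}
The sum is taken in an eigenbasis, omitting zero eigenvalues. Thus $\mathcal Q_X$ is a nonnegative quadratic form. By the integral formula, it decreases when $X$ increases.

Next, let $W$ be symmetric, with orthonormal eigenvectors $v_a$ and eigenvalues $|\omega_1|\ge|\omega_2|\ge\cdots$. For symmetric $r$, define
\[
\mathcal G(r)=\sum_{a\le b}|\omega_a|\,\omega_b^2\,(rv_a\cdot v_b)^2 .
\]

\begin{lemma}\label{LemTrace}
We have
\[
|\tr(Wr)^3|\le3\|r\|\,\mathcal G(r),\qquad\mathcal G(r)\le\tfrac43\mathcal Q_{W^2}(WrW),\qquad\mathcal G(r)\le\|W\|\,\|rW\|_{\rm HS}^2 .
\]
\end{lemma}

\begin{proof}
Let $W_a=\sum_{b\ge a}\omega_b\,v_b\otimes v_b$. The difference $\tr(W_ar)^3-\tr(W_{a+1}r)^3$ is a sum of three terms $\omega_a\,(rW'rv_a)\cdot(W''rv_a)$, with $W',W''\in\{W_a,W_{a+1}\}$. Each is at most $|\omega_a|\,\|r\|\,|W_arv_a|^2$ in modulus. Summing over $a$ gives the first inequality. The other two follow from \eqref{hess} and the definition of $\mathcal G$.
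\end{proof}

\subsection{Proof of Proposition \ref{PropTri}}
Let $k^{(l)}$ be the last element of the block of length $2^l$ containing $k$. We use the Rademacher--Menshov decomposition
\[
M_i(k)=M_i(N)+\sum_{l<n}\big[M_i(k^{(l)})-M_i(k^{(l+1)})\big].
\]
Each term is a block sequence of energy at most $\|M_i\|_V^2$. Since $k^{(l)}\ge k$, each satisfies the hypothesis with $2\mu$. It therefore suffices to treat three block sequences, of total energy $e$, and to prove the bound $O(L^4\mu e)$.

Averaging over small dyadic squares increases neither the energies nor the operator norms. By a limiting argument, we may thus regard the $M_i(k)$ as finite matrices indexed by small intervals, which we call cells.

\emph{Step 1: the form as a trace.}
Fix $u$ and $s\in[2^{-k},2^{1-k}]$. Let $w_i$ be the diagonal matrix of the masses which $\gamma_s(\cdot-u_i)$ gives to the cells of $x_i$. Let $W$ be the symmetric $3\times3$ block matrix with zero diagonal blocks whose $(1,2)$ block is $w_1^{1/2}M_3(k)w_2^{1/2}$, and similarly for the other pairs. Let $P_i$ be the three block projections. Splitting the $M_i(k)$ into $k$-squares and summing the Gaussian tails gives
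\begin{equation}\label{Wop}
\|W\|\lesssim\mu\ell_k/s\lesssim L\mu .
\end{equation}

Put $\partial_i=s\,\partial/\partial u_i$, and define diagonal matrices $r_i$ by $\partial_iw_i=r_iw_i$. The entries of $r_i$ are the Gaussian averages of $(x_i-u_i)/s$ over the cells. Let $r=r_1\oplus r_2\oplus r_3$. Define $\tilde r$ in the same way, with $(x_i-u_i)/s$ replaced by $0$ where its modulus exceeds $L$. Then $\|\tilde r\|\le L$, and the innermost integral in $t_k^y$ equals $\frac16\tr(W\tilde r)^3$.

Since $WP_iW\le W^2$, Lemma \ref{LemTrace} and the monotonicity of \eqref{hess} give
\begin{equation}\label{tr}
|\tr(W\tilde r)^3|\lesssim L\sum_{i=1}^3\mathcal Q_{WP_iW}(Wr_iW)+L^2\mu\,\|(r-\tilde r)W\|_{\rm HS}^2 .
\end{equation}
Let $\rho=\gamma_{Ls}(y+u_1+u_2+u_3)$. On the region of integration, $(Ls)^{-1}\lesssim\rho$. Also
\[
\int\|(r-\tilde r)W\|_{\rm HS}^2\,\rho\,\d u\lesssim e\int_{|x|>L}x^2\gamma(x)\,\d x\lesssim e/N .
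\]
So the last term of \eqref{tr} contributes $O(L^2\mu e)$ in total. By symmetry, it remains to prove
\begin{equation}\label{goal}
\int_{2^{-N}}^1\int_{\R^3}\mathcal Q_{WP_2W}(Wr_2W)\,\rho\,\d u\,\frac{\d s}s\lesssim L^3\mu e .
\end{equation}

\emph{Step 2: heat flow.}
Put $X_i=P_2WP_iWP_2$ for $i=1,3$, and
\[
\Psi=\tr(X_1+X_3)^{3/2}=\tr(WP_2W)^{3/2},\qquad\Psi^{(i)}=\tr X_i^{3/2}.
\]
These are smooth functions of $(w_1,w_2,w_3)$, because the ranks involved are constant. Multiplied by $\rho$, they and their derivatives decay rapidly in $u$. If $\Phi$ is one of them, let $\Phi_{ij}$ be its second derivative in the directions $\partial_iw_i$ and $\partial_jw_j$.

We have $s\partial_sw_i=\partial_i^2w_i$, and hence $s\partial_s\Phi=\sum_i(\partial_i^2\Phi-\Phi_{ii})$. Moreover
\[
\partial_1\partial_3\Phi=\Phi_{13},\qquad\partial_i^2\rho=\partial_1\partial_3\rho=L^{-2}s\partial_s\rho .
\]
Integration by parts gives, on each interval $2^{-k}<s<2^{1-k}$,
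\begin{equation}\label{heat}
-s\partial_s\int\Phi\rho\,\d u=\int\big(\Phi_{11}+\Phi_{22}+\Phi_{33}-(3+L^2)\Phi_{13}\big)\rho\,\d u .
\end{equation}

For each $i$, the function $\Phi$ can be written as $\tr X^{3/2}$ with $X$ affine in $w_i$. Thus $\Phi_{ii}\ge0$. Specifically,
\[
\Psi_{22}=\mathcal Q_{WP_2W}(Wr_2W),\qquad\Psi^{(i)}_{ii}=\mathcal Q_{X_i}(\partial_iX_i),\qquad\Psi^{(i)}_{13}=0 .
\]
The term $\Psi_{13}$ is the bilinear form of $\mathcal Q_{X_1+X_3}$ evaluated at $\partial_1X_1$ and $\partial_3X_3$. By Cauchy--Schwarz and monotonicity, $|\Psi_{13}|\le\Psi^{(1)}_{11}+\Psi^{(3)}_{33}$. So \eqref{heat} yields
\begin{equation}\label{diss}
\int\Psi_{22}\,\rho\,\d u\le-s\partial_s\mathcal E,\qquad\mathcal E=\int\big(\Psi+(3+L^2)(\Psi^{(1)}+\Psi^{(3)})\big)\rho\,\d u\ge0 .
\end{equation}

\emph{Step 3: changes of the matrices.}
By convexity and \eqref{Wop},
\[
0\le\tr(X_1+X_3)^{3/2}-\tr X_3^{3/2}\le\tfrac32\|X_1+X_3\|^{1/2}\tr X_1\lesssim L\mu\tr X_1 ,
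\]
and likewise $\tr X_1^{3/2}\lesssim L\mu\tr X_1$. Furthermore $\int\tr X_1\,\rho\,\d u=\|M_3(k)\|_2^2$. Consequently, replacing $M_3(k)$ by zero changes $\mathcal E$ by $O(L^3\mu\|M_3(k)\|_2^2)$, whichever admissible matrix $M_1$ is present. The same holds with the two matrices exchanged.

At the end of a block we replace the old matrix by zero, and then zero by the new matrix. It follows that $\mathcal E(2^{-N})$ and the moduli of all jumps of $\mathcal E$ add up to $O(L^3\mu e)$. Integrating \eqref{diss} proves \eqref{goal}. \qed

\section{Proof of Theorem \ref{ThmModel}}\label{SecProof}

Let $\mathcal C$ be the best constant in $\sum_kT_k(F)\le\mathcal C\prod|E_j|^{1/4}$. It is finite by \eqref{triv}. We will show that $\mathcal C\le\frac12\mathcal C+O(N^{9\eps})$.

\subsection{Normalization and choice of grids}
Let $\m=\max|E_j|$. If $\min|E_j|\le N^{-4}\m$, then \eqref{triv} gives the bound $N\min|E_j|\le\prod|E_j|^{1/4}$. Otherwise, multiply $F_j$ by $h_j=(\m/|E_j|)^{1/4}\in[1,N]$. We then have
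\[
|F_j|\le h_j\one_{E_j},\qquad\|F_j\|_2^2\le\m h_j^{-2},\qquad\prod h_j|E_j|^{1/4}=\m .
\]

Given grids $\mathcal D^0,\dots,\mathcal D^3$, call $u\in\R^4$ \emph{good} at scale $k$ if each interval $[u_i-8L2^{-k},u_i+8L2^{-k}]$ lies in a $k$-interval of $\mathcal D^i$. These intervals are shorter than $\ell_k/3$. So every $u$ is good for one of the $81$ choices of the $\mathcal D^i$ among the three standard shifted grids. Fix one choice, and let $T_k'$ be $T_k$ with $u$ restricted to the good points. It suffices to prove
\begin{equation}\label{aim}
\sum_kT_k'(F)\le\tfrac1{200}\,\mathcal C\m+O(N^{9\eps}\m).
\end{equation}

\subsection{Construction of the decomposition}
Put $\lambda_\nu=N^{1-\nu\eps}$. Let $\nu_*$ be the least multiple of $4$ with $\lambda_{\nu_*}\le N^{-3}$. Then $\nu_*\lesssim1$ and $\lambda_{\nu_*}\ge N^{-4}$. For $0\le\nu\le\nu_*$ set
\[
H_\nu=N^{5^\nu},\qquad B_\nu=H_{\nu_*}^{\,3\cdot5^{\nu_*-\nu}} .
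\]
The $H_\nu$ increase, while $B_{\nu-1}=B_\nu^5$. Also $B_\nu\ge H_{\nu_*}^3$ and $\log B_\nu\lesssim n$.

Start from the constant sequences $V_j^0(k)=F_j$, regarded as having one block. By \eqref{LW}, they are $(\lambda_0,B_0,H_0)$-regular. At step $\nu=1,\dots,\nu_*$, take $j\equiv\nu\pmod4$. Apply Proposition \ref{PropReg}, with parameters $(\lambda_\nu,B_\nu,H_\nu)$, to each of the block sequences whose sum is $V_j^{\nu-1}$. This gives
\[
V_j^{\nu-1}=V_j^\nu+S^\nu+Z^\nu,\qquad S^\nu(k)=\sum c_\alpha g^\alpha(k),
\]
where $V_j^\nu$ is the sum of the regular terms and
\begin{equation}\label{mass}
\lambda_\nu\sum c_\alpha|Q_\alpha|\lessapprox\m h_j^{-2},\qquad H_\nu\|Z^\nu(k)\|_1\lessapprox\m .
\end{equation}
For $i\ne j$, put $V_i^\nu=V_i^{\nu-1}$.

Every $V_i^\nu$ is a sum of $\lessapprox1$ block sequences, each of energy at most $\m h_i^{-2}$. At step $\nu$, the block sequences with index $i\ne j$ were produced at one of the previous three steps, or are the initial ones. They are therefore
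\begin{equation}\label{others}
(\lambda_{\nu-3},B_\nu^5,H_{\nu-1})\text{-regular}.
\end{equation}

\subsection{Stopping along segments}
Let $q_j$ be the sum of the following functions:
\begin{itemize}
\item the densities of all block sequences in $V_j^0,\dots,V_j^{\nu_*}$;
\item for each step $\nu\equiv j\pmod 4$, the function $\lambda_\nu\sum_\alpha c_\alpha\one_{Q_\alpha}\sum_i(g_i^\alpha)^2$ formed from the atoms of $S^\nu$.
\end{itemize}
Put $A_j=N^\eps h_j^2$. By \eqref{mass},
\begin{equation}\label{Aq}
A_j\|q_j\|_1\lessapprox N^\eps\m .
\end{equation}

For $i\ne j$, the \emph{$k$-segment in direction $i$} through a point $x^j$ is obtained by letting $x_i$ vary over its $k$-interval. Let $\theta^i_{j,k}(x^j)=1$ if, for all $1\le k'\le k$, the average of $q_j$ on the $k'$-segment in direction $i$ through $x^j$ is at most $A_j$. Otherwise let $\theta^i_{j,k}(x^j)=0$. Put $\theta_{j,k}=\prod_{i\ne j}\theta^i_{j,k}$.

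These functions are nonincreasing in $k$. The function $\theta^i_{j,k}$ depends on $x_i$ only through its $k$-interval, so on each $k$-cube it is a function of two variables. The maximal theorem on each line gives
\[
|\{\theta_{j,N}=0\}|\le3\|q_j\|_1/A_j\lessapprox N^{-\eps}|E_j| .
\]
For sequences $V_j$, define the form
\[
\mathbf T(V_0,\dots,V_3)=\sum_kT_k'\big(V_0(k)\theta_{0,k},\dots,V_3(k)\theta_{3,k}\big),
\]
which is sublinear in each argument.

\begin{lemma}\label{LemAbs}
$\sum_kT_k'(F)\le\mathbf T(V_0^0,\dots,V_3^0)+\frac1{200}\mathcal C\m$.
\end{lemma}

\begin{proof}
Insert the cutoffs one at a time. This creates four error terms. In each of them, one input is $F_j(1-\theta_{j,k})$, and the others are $F_i$ or $F_i\theta_{i,k}$.

An initial or final segment of $\{1,\dots,N\}$ is a disjoint union of blocks of distinct lengths. Hence each input is a sum of at most $n+1$ block sequences whose pieces $V_\sigma$ are restrictions of the corresponding $F_i$ to pairwise disjoint sets. For the input $F_j(1-\theta_{j,k})$, these sets lie in $\{\theta_{j,N}=0\}$.

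With independent random signs, $V_\sigma=\mathbb E\,\epsilon_\sigma\sum_{\sigma'}\epsilon_{\sigma'}V_{\sigma'}$. By convexity of $T_k$ in each argument, we may replace each block sequence by the function $\sum_{\sigma'}\epsilon_{\sigma'}V_{\sigma'}$ and take expectations. This function does not depend on $k$, so the definition of $\mathcal C$ applies. The errors are therefore $\lessapprox N^{-\eps/4}\mathcal C\m$, which suffices for large $N$.
\end{proof}

\subsection{Proof of \eqref{aim}: main argument}
By sublinearity, $\mathbf T(V^0)$ is at most $\mathbf T(V^{\nu_*})$ plus two terms for each step $\nu$. In these terms, the argument of index $j\equiv\nu$ is $S^\nu$ or $Z^\nu$, and the other arguments are the $V_i^\nu$. By \eqref{triv}, \eqref{mass} and \eqref{others}, the term with $Z^\nu$ is
\[
\lessapprox N\m H_\nu^{-1}H_{\nu-1}^3\le\m .
\]
Together with Lemma \ref{LemAbs}, the next two lemmas prove \eqref{aim}, and with it Theorem \ref{ThmModel}.

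\begin{lemma}\label{LemMain}
The term with $S^\nu$ is $\lessapprox N^{8\eps}\m$.
\end{lemma}

\begin{lemma}\label{LemRem}
$\mathbf T(V_0^{\nu_*},\dots,V_3^{\nu_*})\lessapprox\m$.
\end{lemma}

\subsection{Proof of Lemma \ref{LemMain}}
By symmetry, assume $j=0$. By sublinearity, replace $V_i^\nu$ by one of its block sequences $U_i$, for $i=1,2,3$. Write $B=B_\nu$ and $\lambda=\lambda_{\nu-3}$. Then $|U_i|\le\min\{B^{1/3},\lambda B\}$ and $B\ge N^{15}$.

\emph{Step 1: freezing $x_0$.}
Fix a decaying atom $g(k)=\prod g_i\chi_{i,k}$ of $S^\nu$, born on the $k_0$-cube $Q=I_1\times I_2\times I_3$. Label its factors so that $g_i$ does not depend on $x_i$. For each $x_0$, define a function of $(x_2,x_3)$ by
\[
M_1(k)=\big[U_1(k)\theta_{1,k}\big](x_0,x_2,x_3)\;g_1\chi_{1,k}\;\vartheta_1\;\theta^1_{0,k}(-x_0-x_2-x_3,x_2,x_3).
\]
Here $\vartheta_1(x_2,x_3)$ is the value of $\theta^1_{0,k_0}$ for $x_1\in I_1$. Define $M_2(k)$ and $M_3(k)$ symmetrically.

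Let $u$ be good at scale $k\ge k_0$, with $|\sum u_i|\le Ls$, and let $x$ lie in the support of $\prod\varphi_s(x_i-u_i)$. Then both $x_1$ and $-x_0-x_2-x_3$ are within $4Ls\le8L2^{-k}$ of $u_1$. So they lie in the same $k$-interval, and $\theta^1_{0,k}$ takes the same value at both. Since $\theta_{0,k}\le\theta_{0,k_0}$, we obtain
\[
g(k)\theta_{0,k}\prod_{i=1}^3U_i(k)\theta_{i,k}=M_1(k)M_2(k)M_3(k)
\]
at such points $x$.

We also have $|\sum x_i|\le5Ls\le\ell_{k_0}$ there. So only $x_0\in J$ matters, where $J$ is the union of the $O(1)$ $k_0$-intervals meeting $-(I_1+I_2+I_3)+[-\ell_{k_0},\ell_{k_0}]$. Take the $x_0$ integral outside the absolute value, and integrate in $u_0$. This gives
\begin{equation}\label{freeze}
\mathbf T(g,U_1,U_2,U_3)\lesssim\int_J\sum_kt_k^{x_0}\big(M_1(k),M_2(k),M_3(k)\big)\,\d x_0 .
\end{equation}

\emph{Step 2: operator norms.}
Consider $M_1(k)$ on a $k$-cube $I_0\times R$. Its cutoffs are of three kinds.
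\begin{itemize}
\item The factors $\theta^0_{1,k}$ and $\vartheta_1$ depend only on $(x_2,x_3)$. We absorb them into $g_1\chi_{1,k}$.
\item For fixed $x_0$, the factors $\theta^2_{1,k}$ and $\theta^3_{1,k}$ each depend on one variable. They do not increase the operator norm.
\item The last factor is a sum of at most four terms. Each is an indicator function of $(x_2,x_3)$, independent of $x_0$, times the indicator that $x_0+x_2+x_3$ lies in an interval.
\end{itemize}
Lemma \ref{LemOp} and \eqref{others} now show that $\|M_1(k)\|_{\op,R}\lessapprox\lambda$, for all $x_0\in I_0$ outside a set of measure at most $4B^{-6}|I_0|$. The same holds for $M_2$ and $M_3$.

Let $M_i'(k)$ be $M_i(k)$, set to zero on the squares $R$ for which $x_0$ is exceptional. Since $|M_i(k)|\le B^{4/3}$,
\[
\int_J\|M_i(k)-M_i'(k)\|_p^p\,\d x_0\lesssim B^{4p/3-6}|Q|,\qquad p=1,2 .
\]
The case $p=1$ shows that replacing $M_i$ by $M_i'$ in \eqref{freeze} costs $O(NB^{-2}|Q|)$. The case $p=2$ gives $\int_J\|M_i-M_i'\|_V^2\,\d x_0\lesssim NB^{-3}|Q|$. Apply Proposition \ref{PropTri} to the $M_i'$, and note that $L^4\lambda\le N^2$. We get
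\begin{equation}\label{oneatom}
\mathbf T(g,U_1,U_2,U_3)\lessapprox L^4\lambda\sum_{i=1}^3\int_J\|M_i\|_V^2\,\d x_0+B^{-1}|Q| .
\end{equation}

\emph{Step 3: variation norms.}
At each point, $M_1(k)$ equals $U_1(k)g_1$ for $k$ in an interval starting at $k_0$, and vanishes for all other $k$. This interval is empty unless $\vartheta_1\theta^0_{1,k_0}=1$. Since the density of $U_1$ is at most $q_1$,
\[
\|M_1\|_V^2\lesssim\int g_1^2\,\vartheta_1\,q_1\,\theta^0_{1,k_0}\,\d x_2\,\d x_3 .
\]
Let $\mathcal M$ be the Hardy--Littlewood maximal operator in the variable $x_0$, and put
\[
q_1^*(x_1,x_2,x_3)=\min\big\{A_1,\ \mathcal Mq_1(-x_1-x_2-x_3,x_2,x_3)\big\}.
\]
For $(x_1,x_2,x_3)\in Q$, we have $\int_Jq_1\theta^0_{1,k_0}\,\d x_0\lesssim|I_1|\,q_1^*(x_1,x_2,x_3)$. Hence
\begin{equation}\label{var}
\int_J\|M_1\|_V^2\,\d x_0\lesssim\int_Qg_1^2\,\theta^1_{0,k_0}\,q_1^* .
\end{equation}

\emph{Step 4: summing over the atoms.}
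Let $k_\alpha$ be the scale of $Q_\alpha$, and put
\[
G=\lambda_\nu\sum_\alpha c_\alpha\one_{Q_\alpha}(g_1^\alpha)^2\,\theta^1_{0,k_\alpha}.
\]
Clearly $G\le q_0$. We claim that also $G\le A_0$. At a point where $G\neq0$, let $k$ be the last scale with $\theta^1_{0,k}=1$. Only terms with $k_\alpha\le k$ contribute, and they are constant on the $k$-segment in direction $1$ through the point. Their sum is thus at most the average of $q_0$ on this segment, which is at most $A_0$.

It follows that $\|G\|_2^2\le A_0\|q_0\|_1$. The weak type $(1,1)$ bound for $\mathcal M$ gives $\|q_1^*\|_2^2\lesssim A_1\|q_1\|_1$. By Cauchy--Schwarz and \eqref{Aq},
\[
\int Gq_1^*\lessapprox N^\eps\m .
\]
The indices $2$ and $3$ are treated in the same way. Multiply \eqref{oneatom} by $c_\alpha$, and sum using \eqref{var} and \eqref{mass}:
\[
\mathbf T(S^\nu,U_1,U_2,U_3)\lessapprox L^4\,\frac{\lambda_{\nu-3}}{\lambda_\nu}\,N^\eps\m+\frac{\m}{B\lambda_\nu}\lesssim N^{8\eps}\m .\qed
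\]

\subsection{Handling the remainder: proof of Lemma \ref{LemRem}}
Replace each $V_j^{\nu_*}$ by one of its block sequences $U_j$. All of them are bounded by $H=H_{\nu_*}$. Since $4$ divides $\nu_*$, the function $U_0(k)$ is $(N^{-3},H^3)$-uniform at scale $k$.

For good $u$, the function $\prod\varphi_s(x_i-u_i)$ is supported in a product $I_0\times Q$ of $k$-intervals, and each of its factors is $O(L/\ell_k)$. For $x_0\in I_0$, let
\[
a(x_0)=\max_{1\le j\le3}\big\l[U_j(k)\theta_{j,k}](x_0,\cdot)\big\r_{Q,2}.
\]
The definition of the cutoffs gives $a(x_0)\le\max A_j^{1/2}\le N^{3/2}$.

Fix $x_0$, and write $a=a(x_0)$. As a function on $Q$, the integrand in $T_k'$ equals $O(L^4\ell_k^{-4})\,U_0(k)\,g_1g_2g_3$. Here the $g_i$ are functions of pairs of variables, which absorb $\theta_{0,k}$ and the normalized bump functions. They satisfy $|g_i|\le H$ and $\l g_i\r_{Q,2}\le a$.

If $a\ge H^{-2}$, then $a^{-3}g_1g_2g_3$ is an $H^3$-atom, and $|\l U_0(k)g_1g_2g_3\r_Q|\le N^{-3}a^3$. If $a<H^{-2}$, then \eqref{LW} gives the bound $Ha^3$. In both cases the average is at most $N^{-3/2}a^2$.

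The points $u$ belonging to a given $I_0\times Q$ have measure $O(\ell_k^3)$ with respect to $\d u/(Ls)$. Each $k$-cube is a face of $O(1)$ of the products that occur. Therefore
\[
\mathbf T(U_0,\dots,U_3)\lesssim L^4N^{-3/2}\sum_k\sum_{j=1}^3\|U_j(k)\|_2^2\lesssim L^4N^{-1/2}\m\le\m .\qed
\]

\section{Proof of Corollaries \ref{CorFlow} and \ref{CorHigh}}\label{SecCor}

\subsection{Proof of Corollary \ref{CorFlow}}
This is Calder\'on's transference argument. Put $y=x^0$ and $t=x_0+\dots+x_3$. For $j\ge1$, the vector $y-te_j$ is a measure preserving linear function of $x^j$. So Theorem \ref{ThmMain} is equivalent to
\[
\Big|\iint G_0(y)\prod_{j=1}^3G_j(y-te_j)\,K(t)\,\d t\,\d y\Big|\le CN^\eps\prod_{j=0}^3\|G_j\|_4 .
\]
Let $f_0\in L^4$. Apply the estimate to $G_j(y)=f_j(\tau_1^{y_1}\tau_2^{y_2}\tau_3^{y_3}z)\one_{[-A,A]^3}(y)$. Integrate in $z$ using H\"older's inequality, divide by $(2A)^3$, and let $A\to\infty$. Since $K\in L^1$, the left side converges to the pairing of $f_0$ with the operator in the statement. \qed

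\subsection{Proof of Corollary \ref{CorHigh}}
Suppose that the form of dimension $d-1$ has norm at most $\Gamma$ on $L^{p_1}\times\dots\times L^{p_d}$, where $\sum1/p_j=1$. We show that the form of dimension $d$ has norm $O((N\Gamma+N)^{1/2})$ on $L^2\times L^{2p_1}\times\dots\times L^{2p_d}$. The corollary then follows from Theorem \ref{ThmMain} by induction. This use of Cauchy--Schwarz is in the spirit of \cite{DKT}.

As in Section \ref{SecModel}, assume that $K$ satisfies \eqref{mik}. Write $K=\sum_k\psi^k$ as a sum of $O(N)$ Littlewood--Paley pieces, with $\psi^k$ at scale $2^{-k}$. We take $\Gamma$ to be a bound for the kernels $\sum_{k'>k}\psi^{k'}$, which satisfy \eqref{mik} uniformly. Normalize $\|F_j\|_{2p_j}=1$ for $j\ge1$, and put $z=x_1+\dots+x_d$ and
\[
b_k(x^0)=\int\prod_{j\ge1}F_j(x^j)\,\psi^k(x_0+z)\,\d x_0 .
\]
We must estimate $\|\sum b_k\|_2^2$. By H\"older's inequality, $\|b_k\|_2\lesssim1$.

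For $k'>k$, the inner product $\l b_{k'},b_k\r$ is the integral of
\[
\prod_{j\ge1}F_j(x_0,\cdot)\overline{F_j(x_0',\cdot)}\quad\text{against}\quad\psi^{k'}(x_0+z)\,\overline{\psi^k(x_0'+z)} .
\]
Replace the last factor by $\overline{\psi^k(x_0'-x_0)}$. As a function of $(x_0+z,x_0'+z)$, the kernel changes by $O(2^{k-k'})$ in $L^1(\R^2)$. By H\"older's inequality, the resulting error is $O(2^{k-k'})$.

Now sum over $k'>k$, with $x_0$ and $x_0'$ fixed. What remains is a translated simplex form of dimension $d-1$. Thus
\[
\Big|\sum_{k'>k}\l b_{k'},b_k\r\Big|\lesssim1+\Gamma\iint|\psi^k(x_0'-x_0)|\prod_{j\ge1}\|F_j(x_0,\cdot)\|_{2p_j}\|F_j(x_0',\cdot)\|_{2p_j}\,\d x_0\,\d x_0' .
\]
The right side is $O(1+\Gamma)$, again by H\"older's inequality. Summing over $k$ completes the proof. \qed

\end{document}
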